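# Isolated clusters and polar sets of the percolation spectral sample

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two random sets are attached to the crossing of a large square by critical site percolation on the triangular lattice: the **pivotal set** and the **Fourier spectral sample**. Their one-point and two-point marginals coincide. We prove that their laws are nevertheless asymptotically singular, and that their scaling limits are mutually singular. This settles a problem of Garban, Pete and Schramm. The two sets are told apart by a clustering property. After rescaling, the spectral sample has pieces of diameter $\varepsilon$ at distance of order $\sqrt\varepsilon$ from the rest of it, and the pivotal set has none.

We also show that the probability that the spectral sample meets a deterministic set away from the boundary is comparable to the capacity of order $5/4$ of that set. This gives a necessary and sufficient condition for sensitivity to the resampling of a fixed set of sites. It also shows that the scaling limit of percolation can be recovered from outside a compact set exactly when that set has zero capacity.

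## 1 Introduction

### 1.1 The spectral sample and the pivotal set

Consider critical site percolation $\omega$ on the triangular lattice $\mathbb T$, drawn as a colouring of hexagons. Let $\Lambda=[-1,1]^2$. Put $f_n=1$ if $n\Lambda$ has an open left-right crossing, and $f_n=-1$ otherwise. The **pivotal set** $\mathscr P_n$ consists of the sites whose flip changes $f_n$. Expand
$$f_n=\sum_S\widehat f_n(S)\prod_{x\in S}\omega_x .$$
The **spectral sample** $\mathscr S_n$ is the random set with law $\mathbb P[\mathscr S_n=S]=\widehat f_n(S)^2$. It governs the noise sensitivity of crossings [BKS99] and the exceptional times of dynamical percolation [SS10, GPS10]. See [GS14] for an introduction.

For all sites $x,y$ one has $\mathbb P[x,y\in\mathscr S_n]=\mathbb P[x,y\in\mathscr P_n]$. Garban, Pete and Schramm observed that the two sets have different lower tails [GPS10, Remark 4.6]. That observation concerns events of vanishing probability. In the list of open problems closing [GPS10], they asked for a proof that the two laws are asymptotically singular, or that their scaling limits are singular.

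Since then, the pivotal measure has been constructed [GPS13], atypically small spectral samples of the one-arm event have been shown to cluster [GV19], and spectral samples have been defined for continuum models [Van21, BPY24]. Sharp noise sensitivity has also been proved without spectral tools [TV23]. To our knowledge, the singularity problem has remained open.

### 1.2 Resampling a fixed set of sites

Let $\omega^U$ be obtained from $\omega$ by resampling the sites of a deterministic set $U$. Then
$$\mathbb P[\mathscr S_n\cap U\ne\emptyset]=2\,\mathbb P[f_n(\omega)\ne f_n(\omega^U)].\tag{1.1}$$
Such **selective noise** was proposed in [BKS99], and sufficient conditions for sensitivity and for stability are given in [GPS10, Section 8].

There is a continuum version of the question. Schramm and Smirnov [SS11] proved that the scaling limit of percolation is determined by its restrictions to the two sides of a rectifiable curve. The problem of rougher boundaries motivated [Tsi14]. First and second moment estimates place the threshold at dimension $5/4$ (see [GPS10]). They leave undecided the sets of that dimension on which the two estimates disagree, and they do not give the order of (1.1) for a general $U$.

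### 1.3 Main results

**Theorem 1.1.** *The total variation distance between the laws of $\mathscr S_n$ and $\mathscr P_n$ tends to $1$. Moreover, any subsequential limits in law of $\mathscr S_n/n$ and $\mathscr P_n/n$, for the Hausdorff topology, are mutually singular.*

The pivotal set is non-empty with probability bounded below, so the theorem remains true if both sets are conditioned to be non-empty.

The event that separates the two laws is explicit. Write $B(x,r)=x+[-r,r]^2$ and $\Lambda_n^\theta=(1-\theta)n\Lambda$.

**Definition 1.2.** A set $F$ has an **$(r,R)$-isolated cluster** at $x$ if $\emptyset\neq F\cap B(x,R)\subseteq B(x,r)$. We let $\mathrm{Iso}(\varepsilon,a,\theta)$ be the family of sets that have an $(\varepsilon n,\varepsilon^an)$-isolated cluster at some point of $\Lambda_n^\theta$.

**Theorem 1.3.** *Let $a\in(0,1)$.*

1. *If $a<11/20$, then $\lim_{\varepsilon\to0}\limsup_n\mathbb P[\mathscr P_n\in \mathrm{Iso}(\varepsilon,a,\theta)]=0$ for every $\theta>0$.*
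2. *If $a<2/5$, the same holds for $\mathscr S_n$.*
3. *If $a>2/5$, then $\lim_{\theta\to0}\liminf_{\varepsilon\to0}\liminf_n\mathbb P[\mathscr S_n\in \mathrm{Iso}(\varepsilon,a,\theta)]=1$.*

We turn to hitting probabilities. Let $|\cdot|$ be the sup norm. For a finite set of sites $U$, put
$$\mathcal E_n(\nu)=\sum_{x,y}\nu(x)\nu(y)\Big(\frac n{1+|x-y|}\Big)^{5/4},\qquad \mathrm{Cap}_n(U)=\sup_\nu\frac{\nu(U)^2}{\mathcal E_n(\nu)},$$
where $\nu$ ranges over the non-zero measures on $U$. For compact $F\subset\mathbb R^2$, the Riesz capacity $\mathrm{Cap}(F)$ is defined in the same way with the kernel $|x-y|^{-5/4}$.

**Theorem 1.4.** *Let $Q$ be a polygonal quad and let $\theta>0$. Let $\mathscr S$ and $\mathscr P$ be the spectral sample and the pivotal set of the crossing of $nQ$. For large $n$, and every set $U\subset nQ$ of sites at distance at least $\theta n$ from the boundary,*
$$c\,\mathrm{Cap}_n(U)\le\mathbb P[\mathscr S\cap U\ne\emptyset]\le C\,\mathrm{Cap}_n(U)\le C'\,\mathbb P[\mathscr P\cap U\ne\emptyset].$$
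*The constants depend only on $Q$ and $\theta$.*

The middle inequality is the new one. It has the following two consequences.

**Corollary 1.5.** *Let $U_n$ be sets of sites. Then $\mathbb E[f_n(\omega)f_n(\omega^{U_n})]\to0$ if and only if for each $\theta>0$ there is $c>0$ such that*
$$\liminf_n\mathrm{Cap}_n(U_n\cap nB)\ge c\,\ell^{5/4}$$
*for every axis-parallel square $B\subset(1-\theta)\Lambda$, where $\ell$ is the side of $B$.*

In the scaling limit of [SS11], let $\mathcal F_O$ be the completed $\sigma$-field generated by the crossings of quads contained in the open set $O$.

**Corollary 1.6.** *For compact $F\subset\mathbb R^2$, one has $\mathcal F_{\mathbb R^2\setminus F}=\mathcal F_{\mathbb R^2}$ if and only if $\mathrm{Cap}(F)=0$.*

For example, percolation factorizes across every Jordan curve of finite $5/4$-dimensional Hausdorff measure, since such a curve has zero capacity.

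**Organization of the paper.** Section 2 lists the tools and outlines the proofs. Section 3 deals with the pivotal set. Theorems 1.1 and 1.3 are proved in Section 4, and Theorem 1.4 and its corollaries in Section 5. Section 6 contains open questions. Two gluing lemmas are proved in the appendix.

## 2 Background and outline of proof

Constants $c,C$ may change from line to line. They may depend on $Q$, $\theta$ and $a$. The constant $s_0$ is large and absolute. We identify a region with the set of its sites.

### 2.1 Arm events and faces

Let $\alpha_4(r,R)$ be the probability of four arms of alternating colours from $\partial B(x,r)$ to $\partial B(x,R)$. For $j=5,6$, let $\alpha_j(r,R)$ be the probability of $j$ disjoint arms, not all of one colour. These quantities equal $1$ if $r\ge R$. When $r=3/5$ the arms start from the neighbours of the site $x$, and we drop $r$ from the notation. By [SW01], and by [DGLZ24] for the first estimate,
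$$\alpha_4(r,R)\asymp (r/R)^{5/4},\qquad \alpha_5(r,R)=(r/R)^{2+o(1)},\qquad\alpha_6(r,R)=(r/R)^{35/12+o(1)}.\tag{2.1}$$
A site of $nQ$ at distance at least $\theta n$ from the boundary is pivotal with probability $\asymp\alpha_4(n)$. For this fact and for separation of arms, see [Kes87, Nol08].

Let $\beta_x^W(r,R)$ be the probability that both $\omega$ and $\omega^W$ have four alternating arms from $\partial B(x,r)$ to $\partial B(x,R)$. It is the squared norm of a conditional expectation given the sites outside $W$. Hence it decreases in $W$ and lies between $\alpha_4(r,R)^2$ and $\alpha_4(r,R)$. It is **quasi-multiplicative** uniformly in $W$ [GPS10, Section 5]: for $r_1\le r_2\le r_3$ with $r_2\ge s_0$,
$$\beta_x^W(r_1,r_2)\,\beta_x^W(r_2,r_3)\le C\beta_x^W(r_1,r_3).\tag{2.2}$$

A **configuration of faces** $\Theta$ at radius $\rho$ around $x$ is a circuit of hexagons surrounding $B(x,\rho)$, made of four monochromatic paths of alternating colours whose junctions lie on $\partial B(x,\rho)$. Let $D_\Theta$ be its interior. Put $u_\Theta=1$ if the two open faces are joined by an open path in $D_\Theta$, and $u_\Theta=-1$ otherwise. The crossing function of a quad containing $\Theta$ depends on the sites of $D_\Theta$ only through $u_\Theta$.

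Explore the interfaces of an annulus from its outer boundary inwards. If exactly four cross it, and any two consecutive ones touch a common hexagon, they **induce** faces $\Theta$ at the inner radius. The exploration reveals nothing in $D_\Theta$. If the annulus has four alternating arms and no faces are induced, it has five disjoint arms.

**Proposition 2.1** (coupling property, [GPS13, Section 3]). *Let $\Theta$ be faces at radius $\rho$ around $x$, and let $s_0\le m\le\rho/10$. Let $\mathcal A_\Theta(m)$ be the event that each face is joined to $\partial B(x,m)$ by an arm of its colour. Given $\mathcal A_\Theta(m)$, the four interfaces issued from the junctions of $\Theta$ induce faces at radius $m$ with probability at least $1-C(m/\rho)^c$. The law of these faces is within total variation distance $C(m/\rho)^c$ of a law that does not depend on $\Theta$.*

### 2.2 Spectral identities and known estimates

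For a real function $g$, write $\widehat{\mathbb Q}_g[X]=\sum_S\widehat g(S)^2X(S)$. Let $E_W$ denote averaging over the sites of $W$. Then
$$\widehat{\mathbb Q}_g[S\cap W=\emptyset]=\|E_Wg\|_2^2=\mathbb E[g(\omega)g(\omega^W)].\tag{2.3}$$
If $f$ is increasing with values $\pm1$, its discrete derivative at $x$ is the indicator that $x$ is pivotal. Applying (2.3) to this derivative gives, for $x\notin W$,
$$\widehat{\mathbb Q}_f[x\in S,\ S\cap W=\emptyset]=\mathbb P[x\text{ is pivotal in }\omega\text{ and in }\omega^W].\tag{2.4}$$
Suppose that $X(S)$ depends only on $S\cap B$. Let $g^\zeta$ be $g$ with the configuration outside $B$ frozen to $\zeta$. Parseval's identity in $\zeta$ gives the **restriction formula**
$$\widehat{\mathbb Q}_g[X]=\mathbb E\big[\widehat{\mathbb Q}_{g^\zeta}[X]\big].\tag{2.5}$$

The next lemma is a form of the bound by jointly pivotal sets from [GV19], which extends [GPS10, Lemma 2.2].

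**Lemma 2.2.** *Let $f$ be the crossing function of a quad. Let $V_1,V_2,W$ be disjoint sets of sites, and let $\mathcal B$ be an event depending on none of them. Take annuli inside the quad, each avoiding $V_1\cup V_2$ and surrounding $V_1$ or $V_2$. Then*
$$\widehat{\mathbb Q}_{f\mathbf 1_{\mathcal B}}[S\text{ meets }V_1\text{ and }V_2,\ S\cap W=\emptyset]\le16\,\mathbb P[\mathcal B;\ \omega\text{ and }\omega^W\text{ have four alternating arms in each annulus}].$$
*The same holds with a single set $V_1$.*

*Proof.* Let $g=(1-E_{V_1})(1-E_{V_2})f$, so that $|g|\le4$. By (2.3), the left side equals $\mathbb E[\mathbf 1_{\mathcal B}\,g(\omega)g(\omega^W)]$. If an annulus surrounding $V_i$ lacks four alternating arms, then $f$ does not depend on the sites it surrounds, and $g=0$. ∎

In particular, if $x,y$ are at distance at least $\theta n$ from the boundary and $d=1+|x-y|$, then
$$\mathbb P[x,y\in\mathscr S]\le C\alpha_4(d)^2\alpha_4(d,n)\le C(dn)^{-5/4}.\tag{2.6}$$
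The same bound holds for $\mathscr P$. Here and below, annuli are truncated at radius $\theta n/2$, which only affects constants.

**Theorem 2.3** ([GPS10, Theorem 1.1 and Section 5]).

1. *We have $\lim_{t\to0}\limsup_n\mathbb P[0<|\mathscr S_n|<tn^2\alpha_4(n)]=0$.*
2. *Let $B\subset n\Lambda$ be a box of radius $r\ge s_0$, let $B'$ be the concentric box of radius $r/3$, and let $W$ be disjoint from $B$. Let $\Gamma(B,W)$ be the probability that $B$ is pivotal as a set in both $\omega$ and $\omega^W$. Then, for $x,y\in B'$,*
$$\mathbb P[x\in\mathscr S_n,\ \mathscr S_n\cap W=\emptyset]\ge c\,\Gamma(B,W)\,\alpha_4(r),$$
$$\mathbb P[x,y\in\mathscr S_n,\ \mathscr S_n\cap W=\emptyset]\le C\,\Gamma(B,W)\,\alpha_4(r)\,\alpha_4(1+|x-y|).$$

The second moment method gives the lower bound in
$$\mathbb P[\mathscr S_n\cap B\ne\emptyset,\ \mathscr S_n\cap W=\emptyset]\asymp\Gamma(B,W).\tag{2.7}$$
The upper bound is (2.3) applied to $(1-E_B)f_n$.

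Finally, the spectral sample stays away from the boundary. If $f'$ depends only on the sites of a set $A$, then $\widehat{\mathbb Q}_f[S\not\subset A]\le\|f-f'\|_2^2$. Take for $f'$ the crossing of a slightly smaller quad. Crossing events are continuous in the quad [SS11], so
$$\eta(\theta):=\limsup_n\mathbb P[\mathscr S\text{ comes within }\theta n\text{ of the boundary}]\xrightarrow[\theta\to0]{}0.\tag{2.8}$$
For the square, $\mathbb P[\mathscr S_n=\emptyset]=\mathbb E[f_n]^2\to0$ by [Smi01]. Theorem 2.3(1) therefore yields
$$\lim_{t\to0}\limsup_n\mathbb P\big[|\mathscr S_n\cap\Lambda_n^\theta|<tn^{3/4}\big]\le\eta(\theta).\tag{2.9}$$

### 2.3 Switches

A large constant $K$ and a small constant $\delta$ are fixed in the appendix.

**Definition 2.4.** Let $B=B(z,s)$ with $s\ge s_0$. In the annulus $B(z,Ks)\setminus B$, explore all interfaces that start on the inner boundary. Call $B$ a **switch** if exactly four of them leave $B(z,Ks/2)$, these four reach the outer boundary, and their endpoints there are at mutual distance at least $\delta Ks$.

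This event does not depend on the sites of $B$. The four interfaces cut the annulus into sectors, lined alternately with open and closed hexagons. The two linings of a sector are joined by a path of their colour, since otherwise a further interface would cross the annulus. Call the cluster of the annulus containing them a **port**. Every monochromatic crossing of the annulus lies in a port.

Continued inwards, the four interfaces pair up in one of two ways. This joins either the two open ports or the two closed ports, and we put $u_B=1$ or $u_B=-1$ accordingly. Given the explored interfaces, $u_B$ is an increasing function of the sites of $B$.

**Lemma 2.5.** *For $x\in B=B(z,s)$ and $W\subset B\setminus\{x\}$,*
$$\mathbb P[B\text{ is a switch, and }x\text{ is pivotal for }u_B\text{ in }\omega\text{ and }\omega^W]\ge c\,\beta_x^W(s).$$

**Lemma 2.6.** *Let $h$ be the crossing function of $B(y,R)$, and let $B_1=B(y,s)$.*

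1. *Suppose $R\ge100Ks$. Condition on explored interfaces that make $B_1$ a switch. With probability at least $c\,\alpha_4(s,R)$, one has $h=u_{B_1}$ for all states of the sites of $B_1$.*
2. *Suppose $R\ge10^4Ks$, and let $B_2=B(z,s)$ with $100Ks\le|z-y|\le400Ks$. Condition on explored interfaces that make both boxes switches. With probability at least $c\,\alpha_4(s,R)$, one has $h=\min(u_{B_1},u_{B_2})$ for all states of the sites of $B_1\cup B_2$.*

Combining Lemmas 2.5 and 2.6(1), for $x\in B_1$, $W\subset B_1\setminus\{x\}$ and $R\ge100Ks$ we get
$$\mathbb P[x\text{ is pivotal for }h\text{ in }\omega\text{ and }\omega^W]\ge c\,\beta_x^W(s)\,\alpha_4(s,R).\tag{2.10}$$

### 2.4 Outline of proof

We start from the strategy of Garban and Vanneuville [GV19]. They needed to separate the spectral sample from its image under an exclusion process. Those two sets have the same size, so they derived singularity from a **clustering property**, estimated through annuli that the sample avoids. We face the same obstacle, because $\mathscr S_n$ and $\mathscr P_n$ have the same first two moments in every region.

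**A. From clustering to singularity.** An empty annulus around a piece of the set costs $\alpha_4^2$ for $\mathscr S_n$ and at most $\alpha_6$ for $\mathscr P_n$, as noted in [GPS10]. The difficulty is to show that isolated clusters occur in $\mathscr S_n$ with probability close to one. The scanning argument of [GPS10] only allows conditioning on the sample avoiding a set, and the absence of an isolated cluster is not an event of that form.

We prove instead that the number of isolated clusters is asymptotically proportional to the size of the sample. The $L^2$ scheme is that of [GPS13]. It transfers to the spectral side because faces reduce a whole region to one bit, and the Fourier weights then factorize.

**B. Four arms in a partly resampled configuration.** It is shown in [GV19, Appendix C] that $\beta^W$ is polynomially smaller than $\alpha_4$ when $W$ is a half-plane. Proposition 5.1 extends this to every $W$, with a gain that accumulates over scales even when each scale contributes very little. It implies an energy bound for the law of the first point of $\mathscr S\cap U$. Testing capacity against a first hitting distribution is classical in Markovian settings [Lyo92, BPP95]. Proposition 5.1 replaces the Markov property.

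## 3 Warm-up: first moment bounds

**Lemma 3.1.** *For $s_0\le r\le R/10$ and $R\le\theta n/10$, the probability that $\mathscr P_n$ has an $(r,R)$-isolated cluster at some point of $\Lambda_n^\theta$ is at most*
$$C(n/r)^2\,\alpha_6(3r,R/2)\,\alpha_4(R,n).$$
*For $\mathscr S_n$, it is at most $C(n/r)^2\alpha_4(r,R)^2\alpha_4(R,n)$.*

*Proof.* Suppose $\mathscr P_n$ has such a cluster at $x$, and let $z\in B(x,r)$ be pivotal. By duality we may assume $f_n=1$. There is a top-bottom path $\gamma$ that is closed except at $z$. Every open left-right crossing passes through $z$. It therefore crosses the annulus $B(x,R)\setminus B(x,r)$ on the left of $\gamma$ and again on the right.

No single site meets all the open crossings of the annulus on the left of $\gamma$, since such a site would be pivotal. By Menger's theorem, two of these crossings are disjoint. The same holds on the right. With the two closed arms of $\gamma$, this gives six disjoint arms.

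Let $x'$ be a point within distance $r$ of $x$ in a fixed net of $C(n/r)^2$ sites. Around $x'$ there are six arms from $3r$ to $R/2$, and four alternating arms from $2R$ to $\theta n/2$. A union bound proves the first claim.

An $(r,R)$-isolated cluster at $x$ is a $(2r,R/2)$-isolated cluster at $x'$. For the second claim, apply Lemma 2.2 with $V_1=B(x',2r)$ and $W=B(x',R/2)\setminus V_1$. The two configurations are independent in $W$, which gives the factor $\alpha_4(r,R)^2$. ∎

For $r=\varepsilon n$ and $R=\varepsilon^an$, the two bounds are $\varepsilon^{11/12-5a/3+o(1)}$ and $C\varepsilon^{1/2-5a/4}$. This proves items 1 and 2 of Theorem 1.3.

## 4 From clustering to singularity: proofs of Theorems 1.1 and 1.3

For a site $x$, define the following functions of $S\cap B(x,R)$:
$$I_x(S)=\mathbf 1\{\emptyset\ne S\cap B(x,R)\subseteq B(x,r)\},\qquad J_x(S)=\mathbf 1\{x\in S\}.$$
We first show that the ratio of their spectral means hardly depends on distant boundary conditions.

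**Lemma 4.1.** *Let $2s_0\le r\le R/10$, and let $\rho/R$ be large enough. There is a number*
$$\lambda=\lambda(r,R,\rho)\asymp\alpha_4(r,R)^2/\alpha_4(R)$$
*such that, for all faces $\Theta$ at radius $\rho$ around $x$,*
$$\big|\widehat{\mathbb Q}_{u_\Theta}[I_x/\lambda-J_x]\big|\le C(R/\rho)^c\,\alpha_4(\rho).$$

*Proof.* Put $m=\sqrt{R\rho}$. Let $X$ be $I_x$ or $J_x$, and set
$$b_{I_x}=\alpha_4(r,R)^2\alpha_4(R,m),\qquad b_{J_x}=\alpha_4(m).$$
By (2.5), $\widehat{\mathbb Q}_{u_\Theta}[X]$ is the expectation of $\Phi(\zeta)=\widehat{\mathbb Q}_{u_\Theta^\zeta}[X]$, where $\zeta$ is the configuration outside $B(x,R)$. The function $\Phi$ has three properties.

- It vanishes unless $B(x,R)$ is pivotal, so it vanishes outside $\mathcal A_\Theta(m)$.
- Given any configuration outside $B(x,m/2)$, its mean is at most $Cb_X$. This follows from the proof of Lemma 2.2, with annuli inside that box.
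- Given that the interfaces from $\Theta$ induce faces $\Theta'$ at radius $m$, we have $u_\Theta=u_{\Theta'}$ and the sites of $D_{\Theta'}$ are unbiased. By (2.5), the conditional mean of $\Phi$ is then $\widehat{\mathbb Q}_{u_{\Theta'}}[X]$, which is at most $Cb_X$.

Proposition 2.1 now provides a number $e_X\in[0,Cb_X]$, independent of $\Theta$, such that
$$\widehat{\mathbb Q}_{u_\Theta}[X]=\mathbb P[\mathcal A_\Theta(m)]\,\big(e_X+O((m/\rho)^c\,b_X)\big).\tag{4.1}$$
Moreover, $\mathbb P[\mathcal A_\Theta(m)]\le C\alpha_4(m,\rho)$.

To bound $e_X$ from below, take for $\Theta$ the four sides of the square, so that $u_\Theta$ is its crossing function $h$. Then $\widehat{\mathbb Q}_h[J_x]\ge c\,\alpha_4(\rho)$. Next let $B=B(x,r)$ and $W=B(x,R)\setminus B$. By independence, then (2.10) with $s=R$ and (2.2),
$$\alpha_4(r/2)\,\Gamma(B,W)\ge\mathbb P[x\text{ is pivotal for }h\text{ in }\omega\text{ and }\omega^W]\ge c\,\alpha_4(r)\,\alpha_4(r,R)^2\alpha_4(R,\rho).$$
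So (2.7) gives $\widehat{\mathbb Q}_h[I_x]\ge c\,\alpha_4(r,R)^2\alpha_4(R,\rho)$.

In both cases, $\widehat{\mathbb Q}_h[X]\ge c\,b_X\alpha_4(m,\rho)$. Hence (4.1) forces $e_X\asymp b_X$ once $\rho/R$ is large. Put $\lambda=e_{I_x}/e_{J_x}$. The main terms in (4.1) cancel, and the error is at most $C(m/\rho)^c\alpha_4(m)\alpha_4(m,\rho)$. ∎

Fix $a\in(2/5,1)$ and $\theta>0$. For small $\varepsilon$ and large $n$, we use the four scales
$$r=\varepsilon n\ \ll\ R=\varepsilon^an\ \ll\ \rho=\varepsilon^{3a/4}n\ \ll\ L=\varepsilon^{a/2}n .$$
Let $N=\sum_{x\in\Lambda_n^\theta}I_x(\mathscr S_n)$ and $M=|\mathscr S_n\cap\Lambda_n^\theta|$. By translation invariance, the same $\lambda$ serves for every site.

**Proposition 4.2.** *We have $\mathbb E[(N/\lambda-M)^2]\le C\varepsilon^c\,n^{3/2}$.*

*Proof.* Put $X_x=I_x/\lambda-J_x$ and $f=f_n$. We must bound the sum of $\widehat{\mathbb Q}_f[X_xX_y]$ over $x,y\in\Lambda_n^\theta$. Write $d=|x-y|$.

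**Distant pairs: $d\ge10L$.** Let $\mathcal G$ be the event that the annuli with radii $\rho$ and $L$ around $x$ and around $y$ both induce faces, say $\Theta_x$ and $\Theta_y$. This event is determined outside $B(x,R)\cup B(y,R)$. By (2.5),
$$\widehat{\mathbb Q}_f[X_xX_y]=\widehat{\mathbb Q}_{f\mathbf 1_{\mathcal G}}[X_xX_y]+\widehat{\mathbb Q}_{f\mathbf 1_{\mathcal G^c}}[X_xX_y].$$

For the first term, condition on the faces and on all sites outside $D_{\Theta_x}\cup D_{\Theta_y}$. The remaining sites are unbiased. By (2.5) again, it suffices to average the spectral mean of $X_xX_y$ for the conditioned function. That function has the form
$$c_0+c_1u_{\Theta_x}+c_2u_{\Theta_y}+c_3u_{\Theta_x}u_{\Theta_y},\qquad |c_3|\le1 .$$
Only sets $S=S_1\cup S_2$ with $\emptyset\ne S_1\subset D_{\Theta_x}$ and $\emptyset\ne S_2\subset D_{\Theta_y}$ contribute. Their Fourier coefficient is $c_3\widehat u_{\Theta_x}(S_1)\widehat u_{\Theta_y}(S_2)$. The conditional spectral mean therefore equals
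$$c_3^2\ \widehat{\mathbb Q}_{u_{\Theta_x}}[X_x]\ \widehat{\mathbb Q}_{u_{\Theta_y}}[X_y].$$
If $c_3\ne0$, there are four alternating arms from $2L$ to $d/3$ around each point, and from $2d$ to $\theta n/2$ around both. Thus $\mathbb P[\mathcal G,\ c_3\ne0]\le C\alpha_4(\rho,d)^2\alpha_4(d,n)$. By Lemma 4.1, the first term is at most $C\varepsilon^c(dn)^{-5/4}$ in absolute value.

For the second term, expand $X_xX_y$ into four products and apply Lemma 2.2 with $\mathcal B=\mathcal G^c$. For a factor $I_x$, use the set $B(x,r)$ and put $B(x,R)\setminus B(x,r)$ into $W$. For a factor $J_x$, use the set $\{x\}$.

The scales below $R$ contribute $C\alpha_4(r,R)^2/\lambda$ for a factor $I_x/\lambda$, and $C\alpha_4(R)$ for a factor $J_x$. These are of the same order. On $\mathcal G^c$, one of the two annuli with radii $\rho,L$ must have five arms. So the second term is at most
$$C\,\frac{\alpha_5(\rho,L)}{\alpha_4(\rho,L)}\,\alpha_4(d)^2\alpha_4(d,n)\le C\varepsilon^c(dn)^{-5/4}$$
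in absolute value. Distant pairs thus contribute at most $C\varepsilon^cn^{3/2}$ in total.

**Close pairs: $d<10L$.** Here we use $X_xX_y\le I_xI_y/\lambda^2+J_xJ_y$. By (2.6), the terms $J_xJ_y$ contribute at most $C(Ln)^{3/4}$. For the terms $I_xI_y/\lambda^2$ there are three ranges.

- If $d>R-r$, enlarge both events by replacing $R$ with $R/3$. Lemma 2.2 bounds the term by $C(dn)^{-5/4}$, and the sum is again at most $C(Ln)^{3/4}$.
- If $2r<d\le R-r$, then $B(y,r)\subset B(x,R)\setminus B(x,r)$, so $I_xI_y=0$.
- If $d\le2r$, use $\widehat{\mathbb Q}_f[I_x]\le C\lambda\alpha_4(n)$. Since $\lambda\asymp r^{5/2}R^{-5/4}$, the sum is at most
$$Cr^2n^{3/4}/\lambda\le C\varepsilon^{5a/4-1/2}n^{3/2}.$$

The last exponent is positive because $a>2/5$. ∎

*Proof of Theorem 1.3(3).* By Proposition 4.2, for every $t>0$,
$$\mathbb P[N=0]\le\mathbb P[M<tn^{3/4}]+Ct^{-2}\varepsilon^c .$$
Let $n\to\infty$, $\varepsilon\to0$, $t\to0$ and $\theta\to0$, in this order, and use (2.8) and (2.9). ∎

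*Proof of Theorem 1.1.* The first assertion follows from Theorem 1.3 with $a=1/2$.

For the second, define two families of compact subsets of the plane.

- A set belongs to $\mathcal C$ if, for some $x\in(1-\theta)\Lambda$, it meets the closed box $B(x,\varepsilon)$ and avoids the open annulus around $x$ with radii $\varepsilon$ and $\sqrt\varepsilon$.
- A set belongs to $\mathcal O$ if, for some such $x$, it meets the open box of radius $2\varepsilon$ and avoids the closed annulus with radii $2\varepsilon$ and $\sqrt\varepsilon/2$.

In the Hausdorff topology, $\mathcal C$ is closed and $\mathcal O$ is open. Also $\mathcal C\subset\mathcal O$. Choose $\theta$ small and then $\varepsilon$ small. By Theorem 1.3(3) and the portmanteau theorem, any limit of $\mathscr S_n/n$ lies in $\mathcal C$ with probability as close to $1$ as we wish. By Lemma 3.1, any limit of $\mathscr P_n/n$ lies in $\mathcal O$ with probability at most $\varepsilon^{1/12+o(1)}$. The two limit laws are therefore singular. ∎

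## 5 Hitting probabilities: proofs of Theorem 1.4 and its corollaries

### 5.1 The four-arm event when an arbitrary set is resampled

Fix a total order $\prec$ on the sites. No constant will depend on it. Write $V_x=\{v\in V:v\prec x\}$. Decomposing according to the first point of $S\cap V$ and using (2.4), we get, for increasing $f$ with values $\pm1$,
$$\widehat{\mathbb Q}_f[S\cap V\ne\emptyset]=\sum_{x\in V}\mathbb P[x\text{ is pivotal in }\omega\text{ and }\omega^{V_x}].\tag{5.1}$$
Accordingly, we measure the weight of $V$ at scale $s$ by
$$q(V,s)=\sum_{x\in V}\beta_x^{V_x}(s).$$
It decreases in $s$. It is subadditive in $V$, because $\beta^W$ decreases in $W$.

Suppose $V\subset B=B(z,s)$. Apply (1.1) and (5.1) to $u_B$, given the explored interfaces, and then use Lemma 2.5. Since $\omega$ and $\omega^V$ are exchangeable,
$$\mathbb P[B\text{ is a switch},\ u_B(\omega)=1,\ u_B(\omega^V)=-1]\ge c\,q(V,s).\tag{5.2}$$
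In particular, $q(V,s)\le C$ for such $V$.

Fix integers $b$ and $k_0$ with $100K\le2^b<200K$ and $2^{k_0-b}\ge s_0$.

**Proposition 5.1.** *Let $y$ be a site and $W$ a set of sites. For $j\ge k_0$, put*
$$W^{(j)}=W\cap\big(B(y,2^{j+1})\setminus B(y,2^j)\big),\qquad q_j=q(W^{(j)},2^j).$$
*Then $q_j\le C$, and for $k_0\le k\le m$,*
$$\beta_y^W(2^k,2^m)\le C\,\alpha_4(2^k,2^m)\exp\Big(-c\sum_{j=k}^mq_j\Big).$$

*Proof.* Put $s_j=2^{j-b}$. Split $W^{(j)}$ into a bounded number of pieces, each inside a box of radius $s_j$ centred at a site of the $j$-th annulus. Subadditivity gives $q_j\le C$. It also gives a piece $V^{(j)}\subset B(z_j,s_j)$ with $q(V^{(j)},s_j)\ge cq_j$.

Intersect $[k,m-b-2]$ with a suitable residue class modulo $b+2$. This gives a set $J$ with
$$\sum_{j\in J}q_j\ge c\sum_{j=k}^mq_j-C.$$
Let $h$ be the crossing function of $B(y,2^m)$, and let $g$ be the indicator that $y$ is pivotal for $h$. Put $\pi(Y)=\|E_Yg\|_2^2$. We add the pieces to $Y$ one at a time, from the inside out.

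Fix $j\in J$. Write $s=s_j$, $V=V^{(j)}$ and $Y=\bigcup_{i\in J,\,i<j}V^{(i)}$. Then $Y\subset B_1:=B(y,s)$ and $V\subset B_2:=B(z_j,s)$. With $G=E_Yg$,
$$\pi(Y)-\pi(Y\cup V)=\tfrac12\,\mathbb E\big[(G(\omega)-G(\omega^V))^2\big].\tag{5.3}$$
The integrand is non-negative, so we may restrict it to the event that:

- both boxes are switches;
- $h=\min(u_{B_1},u_{B_2})$ for all states of the sites of $B_1\cup B_2$;
- $u_{B_2}(\omega)=1$ and $u_{B_2}(\omega^V)=-1$.

This event does not depend on the sites of $B_1$. On it, $G(\omega^V)=0$ and $G(\omega)=E_Y\mathbf 1\{y\text{ is pivotal for }u_{B_1}\}$. The two switches involve disjoint sets of sites. Hence Lemma 2.6(2), Lemma 2.5 and (5.2) show that (5.3) is at least
$$c\,\alpha_4(s,2^m)\,\beta_y^Y(s)\,q(V,s).$$
By independence, $\pi(Y)\le C\beta_y^Y(s)\alpha_4(s,2^m)$. We conclude that
$$\pi(Y\cup V)\le(1-cq_j)\,\pi(Y).$$

Now let $Y$ be the union of all the pieces with $j\in J$. Iterating from $\pi(\emptyset)\le C\alpha_4(2^m)$ gives
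$$\pi(Y)\le C\alpha_4(2^m)\exp\Big(-c\sum_{j\in J}q_j\Big).$$
On the other hand, $Y\subset W$ and $Y\subset B(y,s_m)\setminus B(y,2^k)$. So (2.10), (2.2) and monotonicity give
$$\pi(Y)\ge c\,\beta_y^Y(2^m)\ge c\,\alpha_4(2^k)\,\beta_y^W(2^k,2^m).$$
Comparing the last two displays proves the proposition. ∎

### 5.2 The proof of Theorem 1.4

**The lower bounds.** Let $\nu$ be a measure on $U$. Then $\nu(\mathscr S)$ has mean at least $cn^{-5/4}\nu(U)$. By (2.6), its second moment is at most $Cn^{-5/2}\mathcal E_n(\nu)$. Hence $\mathbb P[\mathscr S\cap U\ne\emptyset]\ge c\,\mathrm{Cap}_n(U)$. The same argument applies to $\mathscr P$.

**The upper bound.** Let $m$ be the largest integer with $2^{m+5}\le\theta n$. After splitting $U$ into a bounded number of parts, we may assume that it lies in one half-open dyadic square of side $2^m$. Order the sites of this square so that each dyadic subsquare is an interval. Put
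$$\nu(x)=\mathbb P[x\in\mathscr S,\ \mathscr S\cap U_x=\emptyset],\qquad x\in U.$$
Then $\nu(U)=\mathbb P[\mathscr S\cap U\ne\emptyset]$. It suffices to prove that $\mathcal E_n(\nu)\le C\nu(U)$.

Fix $y\in U$. Let $D_k$ be the dyadic square of side $2^k$ containing $y$, and put $\nu_k(y)=\nu\{x\in D_k:x\preceq y\}$. We claim that
$$\sum_{k=k_0}^m\frac{\nu_k(y)}{\alpha_4(2^k,2^m)}\le C.\tag{5.4}$$

Use the notation of Proposition 5.1 with $W=U_y$, and put $\Sigma_j=\sum_{i=j}^mq_i$. Let $x\in W^{(j)}\cap D_k$, which forces $j<k$. The set $U_x$ contains $(W^{(j)})_x$. It also coincides with $W$ outside $D_k$, because $D_k$ is an interval. By (2.4) and independence in three disjoint annuli,
$$\nu(x)\le\beta_x^{(W^{(j)})_x}(2^j)\ \alpha_4(2^{j+2},2^k)\ \beta_y^W(2^{k+2},2^m).$$
The remaining points lie in $B(y,2^{k_0})$. There are boundedly many of them, and each has $\nu(x)\le C\alpha_4(2^m)$. Summing over $x$ and using Proposition 5.1 and (2.1), we get
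$$\frac{\nu_k(y)}{\alpha_4(2^k,2^m)}\le C2^{-k}+C\sum_{j=k_0}^{k-1}q_j\,2^{-(k-j)}e^{-c_1\Sigma_k}.$$
The $q_i$ are bounded, so we may decrease $c_1$ until $e^{-c_1\Sigma_k}\le2^{(k-j)/2}e^{-c_1\Sigma_j}$ for all $j<k$. The sum in (5.4) is then at most
$$C+C\sum_j(\Sigma_j-\Sigma_{j+1})\,e^{-c_1\Sigma_j}\le C+C\int_0^\infty e^{-c_1t}\,dt.$$
This proves (5.4).

We finish with the usual comparison of Euclidean and dyadic energies, as in [PP95]. Points at distance at most $2^k$ lie in equal or adjacent dyadic squares $D$ of side $2^k$. Therefore
$$\sum_{|x-y|\le2^k}\nu(x)\nu(y)\le9\sum_D\nu(D)^2\le18\sum_y\nu(y)\nu_k(y).$$
By (2.1) and (5.4),
$$\mathcal E_n(\nu)\le C\sum_y\nu(y)\sum_{k=k_0}^m\frac{\nu_k(y)}{\alpha_4(2^k,2^m)}\le C\nu(U).\qquad∎$$

### 5.3 The proof of Corollary 1.5

By (2.3), the correlation equals $\mathbb P[\mathscr S_n\cap U_n=\emptyset]$.

**Necessity.** It is enough to treat squares $B$ whose side $\ell$ is small in terms of $\theta$. Put $s=\ell n$ and $V=U_n\cap nB$, and choose a site $z$ with $nB\subset B(z,s)$. Apply (2.7) with $W$ the complement of $nB$. Then $\Gamma(nB,W)=\mathbb P[nB\text{ is pivotal}]^2$, so
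$$\mathbb P[\emptyset\ne\mathscr S_n\subset nB]\ge c\,\alpha_4(s,n)^2.$$
Decomposing according to the first point of $V$ and using (2.4) gives
$$\mathbb P[\mathscr S_n\subset nB,\ \mathscr S_n\cap V\ne\emptyset]\le C\,q(V,s)\,\alpha_4(s,n)^2.$$
If the correlation tends to $0$, the two left sides differ by $o(1)$. So $q(V,s)\ge c$ for large $n$, with $c$ independent of $B$.

By (5.1) and (2.10), the spectral sample of the crossing of $B(z,n)$ meets $V$ with probability at least $c\ell^{5/4}$. Theorem 1.4 gives $\mathrm{Cap}_n(V)\ge c\ell^{5/4}$.

**Sufficiency.** This direction follows the method of [GPS10, Sections 6 and 8]. Partition $\Lambda_n^\theta$ into squares $B_i$ of side $\ell n$, with central thirds $B_i'$. Put
$$x_i=\mathbf 1\{\mathscr S_n\cap B_i\ne\emptyset\},\quad y_i=\mathbf 1\{\mathscr S_n\cap B_i'\cap U_n\ne\emptyset\},\quad X=\sum_i x_i,\quad Y=\sum_i y_i .$$
For large $n$, each $U_n\cap B_i'$ carries a probability measure of energy at most $C\ell^{-5/4}$. Apply the second moment method to this measure, using Theorem 2.3(2) and (2.7). We obtain $\kappa>0$, independent of $\ell$, such that whenever $i\notin J$,
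$$\mathbb P[y_i=1,\ y_j=0\ \forall j\in J]\ge\kappa\,\mathbb P[x_i=1,\ y_j=0\ \forall j\in J]\ge\kappa\,\mathbb P[x_i=1,\ Y=0].$$
Average over a uniformly random $J\not\ni i$, and sum over $i$. This gives
$$\kappa\,\mathbb E[X;\,Y=0]\le\mathbb E[Y2^{1-Y}]\le1.$$
Hence $\mathbb P[Y=0]\le\mathbb P[X<k]+1/(\kappa k)$ for every $k$.

By Cauchy–Schwarz, $|\mathscr S_n\cap\Lambda_n^\theta|^2\le X\sum_i|\mathscr S_n\cap B_i|^2$. By (2.6), the last sum has mean at most $C\ell^{3/4}n^{3/2}$. So (2.9) implies
$$\limsup_{\ell\to0}\limsup_n\mathbb P[X<k]\le\eta(\theta).$$
Let $k\to\infty$ and then $\theta\to0$. ∎

### 5.4 The proof of Corollary 1.6

We use three facts from [SS11], together with uniqueness of the limit [GPS13, Section 2].

- Finitely many crossing events converge jointly.
- Polygonal quads generate $\mathcal F_{\mathbb R^2}$.
- If $P$ is a finite union of closed grid squares, then $\mathcal F_{\mathrm{int}P}$ and $\mathcal F_{P^c}$ are independent and together generate $\mathcal F_{\mathbb R^2}$.

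Let $f$ be the continuum crossing function of a polygonal quad $Q$, and put $v(F)=\|f-\mathbb E[f\mid\mathcal F_{F^c}]\|_2^2$. For $P$ as above, approximate $f$ in $L^2$ by a function of finitely many crossings in $\mathrm{int}P$ and in $P^c$. By joint convergence, the same function approximates the discrete crossing of $nQ$. Its conditional variance given the outside also converges, by independence. Therefore
$$v(P)=\lim_n\mathbb P[\mathscr S\cap nP\ne\emptyset].$$
For large $n$ we also have $\mathrm{Cap}_n(nP)\asymp\mathrm{Cap}(P)$, with absolute constants. To see this, move mass to a nearest site of $nP$ in one direction, and spread it over a nearby unit square in $nP$ in the other.

Take such sets $P_k$ decreasing to $F$. Then $\mathrm{Cap}(P_k)\downarrow\mathrm{Cap}(F)$, and $v(P_k)\downarrow v(F)$ by martingale convergence. Theorem 1.4 and (2.8) give
$$v(F)\le\eta(\theta)+C(Q,\theta)\,\mathrm{Cap}(F).$$
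If $\mathrm{Cap}(F)=0$, it follows that $v(F)=0$ for every $Q$, and the two $\sigma$-fields agree. Conversely, let $Q$ be a square containing $F$ in its interior. The lower bound in Theorem 1.4 gives $v(F)\ge c\,\mathrm{Cap}(F)$. ∎

## 6 Open questions

1. **Polar sets of the pivotal set.** Is $\mathbb P[\mathscr P\cap U\ne\emptyset]\le C\,\mathrm{Cap}_n(U)$? With Theorem 1.4, this would give the two singular sets comparable hitting probabilities.
2. **The square lattice.** Theorem 1.1 uses that $\alpha_6$ is polynomially smaller than $\alpha_4^2$. Can this be proved for bond percolation on $\mathbb Z^2$ from box-crossing estimates alone?
3. **The most isolated cluster.** What is the exact order of the largest gap around a piece of $\mathscr S_n/n$ of diameter $\varepsilon$ in the bulk? Theorem 1.3 gives $\varepsilon^{2/5+o(1)}$.

## Appendix A: the proofs of Lemmas 2.5 and 2.6

In this appendix, $\rho=Ks$.

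*Proof of Lemma 2.5.* Let $\mathcal A$ be the event that both $\omega$ and $\omega^W$ have four alternating arms from $x$ to $\partial B(x,2\rho)$. Since $W\subset B(x,2s)$, (2.1) and (2.2) give
$$\mathbb P[\mathcal A]\ge c_0K^{-5/4}\beta_x^W(s),$$
with $c_0$ independent of $K$.

Suppose that $\mathcal A$ holds and $B$ is a switch. In each configuration, the four arms reach four different ports by planarity. So $x$ is pivotal for $u_B$ in both.

Suppose that $\mathcal A$ holds and $B$ is not a switch. Then one of the following occurs around $z$:

- there are six arms from radius $3s$ to radius $\rho/2$;
- two interfaces crossing from radius $\rho/2$ to radius $\rho$ end within $\delta\rho$ of each other.

Both events are independent of the arms in $B(x,s)$. The first has probability $K^{-35/12+o(1)}$. The second has probability at most $C\delta^c$, by the interface separation lemma in the appendix of [SS10]. Choose $K$, and then $\delta$, so that each probability is at most $c_0K^{-5/4}/4$. Subtracting proves the lemma. Finally, take $s_0$ large in terms of $K$ and $\delta$. ∎

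*Proof of Lemma 2.6.* We prove item 2. Item 1 is the same construction with one box, using $B(y,10\rho)$ in place of $B(y,10^3\rho)$ below.

It suffices to create the following connections outside $B_1\cup B_2$:

- an open path from one open port of $B_1$ to the left side;
- an open path from the other open port of $B_1$ to an open port of $B_2$;
- an open path from the remaining open port of $B_2$ to the right side;
- for each box, closed paths from its two closed ports to the top and to the bottom.

Indeed, if both switches equal $1$, there is then an open left-right crossing. If either equals $-1$, there is a closed top-bottom crossing.

Each sector meets the outer boundary of its annulus in an arc of length at least $\delta\rho$. The pattern above is planar, so it can be drawn inside $B(y,10^3\rho)$ with corridors of width $c\rho$ and length at most $C\rho$. The corridors start from the middles of the arcs and stay outside the two annuli. Those leading outwards end at the middles of the four sides of $B(y,10^3\rho)$. Corridors of different colours are disjoint. Prolong each corridor through its arc down to radius $\rho/2$.

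For each sector, define an auxiliary configuration. It agrees with $\omega$ outside the box of radius $\rho$ and on the unrevealed sites of that sector. On the rest of that box it uses fresh independent bits. For the corridor between the two boxes, make this substitution at both ends. Given the exploration, each auxiliary configuration is critical percolation.

In each auxiliary configuration, ask for a path along the corridor that is joined to a circuit between radii $0.6\rho$ and $0.7\rho$, both of the colour of the sector. The open requirements are increasing and the closed ones are decreasing. The two families depend on disjoint sets of independent bits. By RSW and FKG, all requirements hold with probability at least $c$.

Follow one of these paths inwards and then around its circuit. It must meet a revealed site, because the circuit goes around the annulus. Until then it stays in the sector or in the corridor outside the box, so it has the required colour in $\omega$. The first revealed site lies well outside radius $\rho/2$, so it belongs to a lining of the sector. The path is therefore attached to the port.

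It remains to extend the four outgoing paths from $\partial B(y,10^3\rho)$ to the four sides of $B(y,R)$. By separation of arms with prescribed landing areas and the generalized FKG inequality [Kes87; Nol08, Section 4], this costs a factor at least $c\,\alpha_4(s,R)$. ∎
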